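\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\np}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}

\begin{document}
\title{The sharp growth law and existence of minimizers\\ for the Faddeev model with large Hopf charge}
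\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the least Faddeev energy of maps from $\R^3$ to $\Sp^2$ with Hopf charge $Q$, which is known to lie between two multiples of $|Q|^{3/4}$. We first prove that its ratio to $|Q|^{3/4}$ has a limit, and we identify the limit as the minimum of a convex integral among divergence-free fields of unit helicity. Secondly, we show that maps of almost least energy converge, after rescaling and along subsequences, to a minimizer of this limit problem. Finally, we prove that a generalized minimizer keeps all but a bounded amount of its charge in one component. Hence the set of charges which admit a minimizer, known to be infinite, has bounded gaps.
\end{abstract}

\tableofcontents

\section{Introduction}\label{secIntro}
This paper concerns the minimization problem
\begin{equation}\label{problem}
 E[Q]\coloneqq\inf\{\cE(u)\mid u\in X,\ \cQ(u)=Q\}
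\end{equation}
for integers $Q$ of large modulus. Here $\cE$ is the \textit{Faddeev energy}
\[
 \cE(u)\coloneqq\int_{\R^3}e(u)\,dx,\qquad e(u)\coloneqq|\nabla u|^2+|F_u|^2,
\]
and $X$ is the set of maps $u\in H^1_{loc}(\R^3;\Sp^2)$ with $\cE(u)<\infty$. The \textit{flux}
\[
 F_u\coloneqq\bigl(u\cdot\partial_2u\times\partial_3u,\ u\cdot\partial_3u\times\partial_1u,\ u\cdot\partial_1u\times\partial_2u\bigr)
\]
is the vector field associated with the pull-back $u^*\omega$ of the area form of $\Sp^2$. The \textit{Hopf charge} $\cQ(u)$ is the normalized helicity of $F_u$; see Section \ref{secMain}.

Problem \eqref{problem} was proposed by Faddeev as a field theory whose particles are closed strings. The level sets of $u$ are the flux lines, and $\cQ(u)$ is the linking number of two of them. Knotted and linked solutions were found numerically in \cite{FN,BS,Sut}. A heuristic argument explains why they form. If a region of size $L$ is filled with flux of density of order one, then the energy is of order $L^3$. The charge counts pairs of flux lines and can be of order $L^4$. One therefore expects that $E[Q]\approx|Q|^{3/4}$, and that a single tangle is cheaper than many separate ones.

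Let us recall what is known. Vakulenko and Kapitanski \cite{VK} proved the lower bound $E[Q]\ge c|Q|^{3/4}$. Lin and Yang \cite{LY1} proved the upper bound $E[Q]\le C|Q|^{3/4}$ and deduced that minimizers exist for infinitely many $Q$; see also \cite{LY2,HLY}. Ward \cite{Ward} conjectured that one may take $c=32\sqrt2\,\pi^2$. This follows from the sharp curl--Sobolev inequality, proved very recently by Wang and Zhang \cite{WZ}. The computations in \cite{Sut} give values of $E[Q]/Q^{3/4}$ about twenty percent above Ward's constant for $Q\le16$. Existence in infinitely many Hopf classes is also known for the conformal energy \cite{Riv}, for its fractional versions \cite{DGM}, and for a model of frustrated magnets \cite{BM}. All these existence results rest on growth laws with different constants in the upper and lower bounds. To our knowledge, it has remained open whether $E[Q]/|Q|^{3/4}$ converges, and no description of minimizers of large charge is available.

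In this paper we answer this question. We first prove that
\[
 \lim_{|Q|\to\infty}\frac{E[Q]}{|Q|^{3/4}}=\min\Bigl\{\int_{\R^3}w(|B|)\,dx\ \Bigm|\ \dive B=0,\ B\text{ has unit helicity}\Bigr\},
\]
where the convex function $w$ is the least energy per unit area of planar maps with a given flux density. Secondly, we prove that the rescaled fluxes of almost minimizers converge, up to translations and subsequences, to a solution of the problem on the right-hand side. Finally, we show that every integer lies within a fixed distance of a charge for which \eqref{problem} has a minimizer. We do not prove that minimizers exist for every $Q$; see Remark \ref{remFinal}.

Our strategy comes from the work of Novaga and Onoue \cite{NO} on the liquid drop model with fractional perimeter, which builds on \cite{Lions,GN,dCNRV}. There, a minimizing sequence is split into components escaping from each other. Small components are absorbed by a large one at a cost which is linear in their volume, whereas their own energy is sublinear. A nonlocal attraction then joins the remaining components. For large volumes, the same splitting is combined with a $\Gamma$-limit, and concavity leaves a single component.

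In \cite{NO} volume is added to a component by dilating it, but a dilation does not change the Hopf charge. Our main task is to find substitutes, and we use two. The first is to dilate the averaged flux while keeping the size of the microscopic pattern fixed. The second is to insert a closed string of length $r$ which links the flux already present. This costs energy of order $r$ and produces charge of order $r^2$, so that linking plays the role of the nonlocal attraction.

Several tools are borrowed. The interpretation of helicity as average linking is due to Arnold \cite{Arn}. Lifts to $\Sp^3$ are standard in this subject \cite{HR,AK}, and the opening of Sobolev maps is due to Brezis and Li \cite{BL}. The use of a magnetic cell problem is modelled on the Ginzburg--Landau theory of bulk superconductivity \cite{SS,FK}.

The paper is organized as follows. Section \ref{secMain} contains the statements, and Section \ref{secPrelim} some preliminary results. In Section \ref{secAsymp} we prove the sharp growth law and the convergence of almost minimizers. In Section \ref{secExist} we prove the existence theorem.

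\section{Main results}\label{secMain}
We begin with the definition of the charge. We set
\[
 \cD\coloneqq\{B\in L^1\cap L^2(\R^3;\R^3)\mid\dive B=0\}.
\]
For $B\in\cD$, we let $A_B\coloneqq\curl(-\Delta)^{-1}B=\cK*B$. The Biot--Savart kernel $\cK$ is smooth away from the origin and homogeneous of degree $-2$. By the Hardy--Littlewood--Sobolev inequality and Plancherel's theorem,
\begin{equation}\label{biot}
 A_B\in H^1(\R^3),\quad\curl A_B=B,\quad\|\nabla A_B\|_2=\|B\|_2,\quad\|A_B\|_3\le C\|B\|_{3/2}.
\end{equation}
We define the helicity and the Hopf charge by
\[
 \cH(B)\coloneqq\frac1{16\pi^2}\int_{\R^3}A_B\cdot B\,dx,\qquad\cQ(u)\coloneqq\cH(F_u).
\]
The bilinear form $\int A_B\cdot B'$ is symmetric on $\cD$. In it, $A_B$ may be replaced by any field in $L^2$ whose curl is $B$, because curl-free and divergence-free fields are orthogonal in $L^2$. Note that $|F_u|=|\Lambda^2\nabla u|\le\frac12|\nabla u|^2$, and that $E[-Q]=E[Q]$ by reflection.

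We use the following known facts. Part (ii) is needed only for the last assertion of Theorem \ref{thmExist}.

\begin{theorem}[\cite{LY1,LY2,HLY}; see also \cite{AK}]\label{thmLY}\leavevmode
\begin{itemize}
\item[(i)] If $u\in X$, then $F_u\in\cD$ and $\cQ(u)\in\Z$.
\item[(ii)] For every integer $Q\ne0$ there exist non-zero integers $Q_1,\dots,Q_M$ such that
\begin{equation}\label{splitting}
 \sum_{i=1}^MQ_i=Q,\qquad\sum_{i=1}^ME[Q_i]\le E[Q],
\end{equation}
and each infimum $E[Q_i]$ is attained.
\end{itemize}
\end{theorem}
A family of minimizers as in (ii) is called a \textit{generalized minimizer}.

Next we define the limit problem. For a map $v$ from a planar domain to $\Sp^2$, we write
\[
 J_v\coloneqq v\cdot\partial_1v\times\partial_2v,\qquad\cG(v)\coloneqq\int\bigl(|\nabla v|^2+J_v^2\bigr).
\]
We fix a point $\np\in\Sp^2$. A \textit{tile of side $\ell$} is a map $v\in H^1_{loc}(\R^2;\Sp^2)$ with $\cG(v)<\infty$ and $v=\np$ outside $D_\ell\coloneqq(0,\ell)^2$. Its \textit{flux density} is $\ell^{-2}\int J_v$, and its \textit{energy density} is $\ell^{-2}\cG(v)$. We let $w(\beta)$ be the infimum of the energy densities of all tiles, of any side, with flux density $\beta$. Then we set
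\begin{equation}\label{limitProblem}
 \cW(B)\coloneqq\int_{\R^3}w(|B|)\,dx,\qquad c_*\coloneqq\inf\{\cW(B)\mid B\in\cD,\ \cH(B)=1\}.
\end{equation}

Our first result is the sharp growth law.

\begin{theorem}\label{thmLimit}
The infimum $c_*$ in \eqref{limitProblem} is positive and attained, and
\[
 \lim_{|Q|\to\infty}\frac{E[Q]}{|Q|^{3/4}}=c_*.
\]
\end{theorem}

\begin{remark}
Ward's constant is not asymptotically sharp. Indeed, by \cite[Corollary 1.2]{WZ}, $\cH(B)=1$ implies $\int|B|^{3/2}\ge16\pi^2$, with equality only if $|B|$ is a multiple of $(\lambda^2+|x-x_0|^2)^{-2}$ for some $\lambda$ and $x_0$. By Lemma \ref{lemW} below, $w(|B|)\ge2|B|+|B|^2\ge2\sqrt2\,|B|^{3/2}$, and the last inequality is strict unless $|B|\in\{0,2\}$. Since $c_*$ is attained, we obtain $c_*>32\sqrt2\,\pi^2$. This remark is not used in the proofs.
\end{remark}

The second result describes maps of almost least energy. In particular, it applies to minimizers.

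\begin{theorem}\label{thmShape}
Let $u_j\in X$ satisfy $Q_j\coloneqq\cQ(u_j)\to+\infty$ and $\cE(u_j)/E[Q_j]\to1$, and set $L_j\coloneqq Q_j^{1/4}$. Then there exist points $x_j\in\R^3$ and a minimizer $B$ of \eqref{limitProblem} such that, along a subsequence,
\[
 F_{u_j}(x_j+L_j\,\cdot)\rightharpoonup B\quad\text{in }L^2,\qquad
 \int\varphi(x)\,e(u_j)(x_j+L_jx)\,dx\to\int\varphi\,w(|B|)\,dx
\]
for every bounded continuous function $\varphi$.
\end{theorem}

Thus no fraction of the energy escapes on the scale $Q^{1/4}$. Our last result shows that much more is true for generalized minimizers.

\begin{theorem}\label{thmExist}
There exists $N_0\in\mathbb N$ with the following property. If non-zero integers $Q_1,\dots,Q_M$ satisfy \eqref{splitting}, then, after relabelling, $\sum_{i\ge2}|Q_i|\le N_0$. In particular:
\begin{itemize}
\item[(i)] $E[k+l]<E[k]+E[l]$ whenever $|k|>N_0$ and $|l|>N_0$;
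\item[(ii)] for every $Q\in\Z$ there exists $Q'$ with $|Q-Q'|\le N_0$ such that $E[Q']$ is attained.
\end{itemize}
\end{theorem}

\section{Preliminary results}\label{secPrelim}
Throughout, $\Ball_R$ is the ball of radius $R$ centred at the origin. The constants $c,C>0$ may change from line to line.

\subsection{The limit functional}

\begin{lemma}[Properties of $w$]\label{lemW}
The function $w$ is even and convex, and $2|\beta|+\beta^2\le w(\beta)\le C(|\beta|+\beta^2)$.
\end{lemma}
\begin{proof}
Evenness follows by reflection. The lower bound follows from $|\nabla v|^2\ge2|J_v|$ and Jensen's inequality. Replacing a tile $v$ by $v(\sqrt t\,\cdot)$ multiplies its flux density by $t$, and its energy density by at most $\max\{t,t^2\}$. Hence $w(t\beta)\le\max\{t,t^2\}\,w(\beta)$ for $t>0$. Since there are smooth tiles of degree one, this gives the upper bound and the continuity of $w$.

Now take two tiles and $\theta\in(0,1)$. We pack $(0,\theta\ell)\times(0,\ell)$ with copies of the first tile and the rest of $D_\ell$ with copies of the second, and we put the value $\np$ on what is left. As $\ell\to\infty$, both densities of the resulting tile converge to the convex combinations with weights $\theta$ and $1-\theta$. Convexity follows from the continuity of $w$.
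\end{proof}

\begin{lemma}[Scaling and density]\label{lemDensity}
We have $0<c_*<\infty$ and
\begin{equation}\label{isop}
 \cW(B)\ge c_*|\cH(B)|^{3/4}\quad\text{for all }B\in\cD.
\end{equation}
The infimum in \eqref{limitProblem} does not change if we require that $B=\curl A$ with $A\in C_c^\infty(\R^3;\R^3)$. Moreover, $E[Q]\ge c|Q|^{3/4}$ for all $Q\in\Z$.
\end{lemma}
\begin{proof}
By \eqref{biot}, $|\cH(B)|^{3/4}\le C\int|B|^{3/2}\le C\int(2|B|+|B|^2)$. This gives $c_*>0$ and the last assertion. Replacing $B$ by $B(\cdot/\lambda)$ multiplies $\cW$ by $\lambda^3$ and $\cH$ by $\lambda^4$, while replacing $B$ by $B(-\,\cdot)$ changes only the sign of $\cH$. This proves \eqref{isop}, and $c_*<\infty$ because $\cH\not\equiv0$.

By Lemma \ref{lemW} and \eqref{biot}, $\cW$ and $\cH$ are continuous on $\cD$ for the norm of $L^1\cap L^2$. It therefore suffices to show that curls of test fields are dense. Let $B\in\cD$, and let $\chi_R$ be a standard cut-off between $\Ball_R$ and $\Ball_{2R}$. Then
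\[
 \curl(\chi_RA_B)=\chi_RB+\nabla\chi_R\times A_B.
\]
The last term tends to zero in $L^2$. Since $B$ is integrable and divergence-free, $\int B=0$, and so
\[
 \frac1R\int_{\Ball_{2R}\setminus\Ball_R}|A_B|\le\int|B(y)|\,\theta(y/R)\,dy,\qquad
 \theta(y)\coloneqq\int_{\Ball_2\setminus\Ball_1}|\cK(x-y)-\cK(x)|\,dx.
\]
The function $\theta$ is bounded and tends to zero at the origin. Hence the last term tends to zero in $L^1$ as well. We conclude by mollifying $\chi_RA_B$.
\end{proof}

\subsection{Planar maps}
We recall an elementary extension property.

\begin{lemma}[Lipschitz extension]\label{lemExt}
Let $1\le k\le m\le3$. Every $\Lambda$-Lipschitz map from $\partial[0,1]^k$ to $\Sp^m$ has a $C(\Lambda)$-Lipschitz extension from $[0,1]^k$ to $\Sp^m$.
\end{lemma}
\begin{proof}
For $\rho\in(0,1)$, the image is covered by $C(\Lambda)\rho^{1-m}$ balls of radius $\rho$. The doubled balls have total measure at most $C(\Lambda)\rho$. Hence the image misses a ball whose radius depends only on $\Lambda$. We project stereographically from the centre of this ball and extend the map as a cone.
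\end{proof}

The next lemma shows that the boundary condition in the definition of a tile is negligible on large squares.

\begin{lemma}[Closing a planar map]\label{lemClose}
Let $\ell\ge16$, and let $v\in H^1(D_\ell;\Sp^2)$ satisfy $G\coloneqq\cG(v)<\infty$. Then there exists a tile $\tilde v$ of side $\ell$ such that
\[
 \cG(\tilde v)\le G+C\ell^{-1/4}(\ell^2+G),\qquad
 \Bigl|\int J_{\tilde v}-\int_{D_\ell}J_v\Bigr|\le C\ell^{-1/4}(\ell^2+G).
\]
\end{lemma}
\begin{proof}
By Fubini's theorem, there is $t\in(1,\sqrt\ell)$ such that the trace $\gamma$ of $v$ on the boundary of $D'\coloneqq(t,\ell-t)^2$ satisfies $\int|\gamma'|^2\,ds\le2\ell^{-1/2}G$, where $s$ is the arc length on $\partial D'$. We write $\gamma=\tilde\gamma\circ\sigma$ with $\sigma(s)\coloneqq\int_0^s(1+|\gamma'|)$, so that $\tilde\gamma$ is a $1$-Lipschitz loop.

We divide the domain of $\tilde\gamma$ into arcs of length between $1$ and $2$, and we join the values at their endpoints to $\np$ by shortest geodesics. Lemma \ref{lemExt} then gives a $C$-Lipschitz homotopy $\tilde\Gamma(\cdot,\tau)$, $\tau\in[0,1]$, from $\tilde\gamma$ to $\np$. The map $\Gamma(s,\tau)\coloneqq\tilde\Gamma(\sigma(s),\tau)$ satisfies $|\partial_\tau\Gamma|\le C$ and $|\partial_s\Gamma|\le C(1+|\gamma'|)$, and therefore $|\nabla\Gamma|^2+J_\Gamma^2\le C(1+|\gamma'|^2)$.

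The square collar of width one around $D'$ is uniformly bi-Lipschitz to $\partial D'\times[0,1]$. We define $\tilde v$ as $v$ in $D'$, as $\Gamma$ in the collar, and as $\np$ elsewhere. The energy and the flux in the collar are bounded by $C(\ell+\ell^{-1/2}G)$. Finally,
\[
 \int_{D_\ell\setminus D'}|J_v|\le2\ell^{3/4}G^{1/2}\le\ell^{-1/4}(\ell^2+G).\qedhere
\]
\end{proof}

We will not approximate tiles by smooth maps in energy. The following weaker property is enough.

\begin{lemma}[Tiles close to smooth ones]\label{lemTame}
Let $\beta,\eps>0$. There exist tiles $v$ and $v^0$, of the same side and both of flux density $\beta$, with the following properties: the energy density of $v$ is at most $w(\beta)+\eps$, the map $v^0$ is smooth on $\R^2$, and $|v-v^0|\le1/2$ a.e.
\end{lemma}
\begin{proof}
Let $\hat v$ be a tile of side $\ell$, flux density $\beta$ and energy density at most $w(\beta)+\eps/2$. Let $\delta>0$ be a small absolute constant. We choose $M$ such that $f\coloneqq|\nabla\hat v|^2\chi_{\{|\nabla\hat v|>M\}}$ satisfies $\int f\le\delta^2$.

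For $\tau>0$, averaging over translations gives a square grid $\Sigma$ of mesh $\tau$ on which $\hat v$ is locally $H^1$ and $\tau\int_\Sigma f\le2\delta^2$. If $\tau$ is small, then each cell $S$ satisfies $\int_S|\nabla\hat v|^2<1$, and the curve $\hat v|_{\partial S}$ has length at most $4\tau M+\sqrt8\,\delta\le3\delta$. We pick a point $p_S$ on this curve. Let $\Pi_S:\Sp^2\to\Sp^2$ act, in geodesic polar coordinates about $p_S$, by changing the radius $\theta$ into $\min\{\theta,(6\delta-\theta)_+\}$. This map is $1$-Lipschitz and fixes $\hat v(\partial S)$.

We set $v\coloneqq\Pi_S\circ\hat v$ on each cell $S$. Then $v\in H^1_{loc}$, and $|\nabla v|\le|\nabla\hat v|$ and $|J_v|\le|J_{\hat v}|$ a.e. Since $v$ and $\hat v$ have the same trace on $\partial S$, the number $\int_S(J_v-J_{\hat v})$ belongs to $4\pi\Z$, by the integrality of the degree of $H^1$ maps \cite{BN}. Its modulus is less than one, so it vanishes.

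The oscillation of $v$ on every disc of radius $\tau$ is at most $C\delta$. Mollifying $v$ at scale $\tau$ and projecting onto $\Sp^2$, we obtain a smooth map $v^0$ with $|v-v^0|\le C\delta\le1/2$. The normalized linear interpolation between $v$ and $v^0$ is continuous in $H^1_{loc}$, so these maps have the same degree. After a translation, both are tiles of side $\ell+8\tau$. We rescale them to restore the flux density $\beta$, and we take $\tau$ small.
\end{proof}

\subsection{Opening and sub-additivity}
We now adapt the opening technique of \cite{BL}, keeping track of the charge. Vector potentials are identified with $1$-forms.

\begin{lemma}[Opening]\label{lemOpen}
Let $\Psi:\R^3\to\R^3$ be smooth, $\Lambda$-Lipschitz, and equal to the identity outside a compact set $T$. Let $u\in X$ and $A\coloneqq A_{F_u}$. For $\xi\in\R^3$, we set
\[
 \Psi_\xi(x)\coloneqq\xi+\Psi(x-\xi),\qquad u_\xi\coloneqq u\circ\Psi_\xi,\qquad m(\xi)\coloneqq\int_Te(u)(\xi+\Psi(x))\,dx.
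\]
Then $\int m(\xi)\,d\xi=|T|\,\cE(u)$. For a.e.\ $\xi$, we have $u_\xi\in X$, the form $\Psi_\xi^*A$ is an $L^2$ potential of $F_{u_\xi}$, and
\[
 \cQ(u_\xi)=\cQ(u),\qquad\int_{\xi+T}e(u_\xi)\le C(\Lambda)\,m(\xi).
\]
\end{lemma}
\begin{proof}
By Fubini's theorem, $\int\!\int_T|f(\xi+\Psi(x))|\,dx\,d\xi=|T|\,\|f\|_1$ for every $f\in L^1$. This gives the first identity. It also shows that, if $f_n\to0$ in $L^2$, then a subsequence satisfies $f_n\circ\Psi_\xi\to0$ in $L^2$ for a.e.\ $\xi$.

We apply this to $u_n-u$, to $A_n-A$ and to their gradients, where $u_n$ and $A_n$ are mollifications. For a.e.\ $\xi$, it follows that the chain rule holds for $u_\xi$, and that $d(\Psi_\xi^*A)=\Psi_\xi^*dA=u_\xi^*\omega$. The energy estimate is a consequence of the chain rule. Since $\Psi_\xi$ is the identity outside a compact set, Stokes' theorem gives $\int\Psi_\xi^*(A_n\wedge dA_n)=\int A_n\wedge dA_n$. Letting $n\to\infty$, we obtain $\cQ(u_\xi)=\cQ(u)$.
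\end{proof}

We denote by $E^c[Q]$ the infimum in \eqref{problem} among maps which are constant outside some ball. Clearly $E[Q]\le E^c[Q]=E^c[-Q]$ and $E^c[1]<\infty$.

\begin{lemma}[Sub-additivity]\label{lemSub}
For all $Q,l\in\Z$, we have
\[
 E[Q+l]\le E[Q]+E^c[l],\qquad E^c[Q+l]\le E^c[Q]+E^c[l].
\]
In particular, $E^c[l]\le|l|\,E^c[1]$.
\end{lemma}
\begin{proof}
Let $u,v\in X$ have charges $Q$ and $l$, with $v$ constant outside $\Ball_{R/2}$. We apply Lemma \ref{lemOpen} with a map $\Psi$ which vanishes on $\Ball_R$. Since $m$ is integrable, we can choose $\xi$ with $m(\xi)$ arbitrarily small. On $\xi+\Ball_R$, the map $u_\xi$ is constant and the potential $\Psi_\xi^*A$ vanishes.

In this ball we replace $u_\xi$ by $Ov(\cdot-\xi)$, where $O\in SO(3)$ matches the constant values. The energies and the fluxes add up. The mixed term $\int\Psi_\xi^*A\cdot F_v(\cdot-\xi)$ is zero, so the new charge is $Q+l$. If $u$ is constant outside a ball, then so is the new map.
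\end{proof}

\section{Asymptotic behavior of minimizers for large charges}\label{secAsymp}
In this section we prove Theorems \ref{thmLimit} and \ref{thmShape}. We first establish a lower and an upper bound in the spirit of $\Gamma$-convergence. We then combine them with concentration-compactness.

\subsection{Lower and upper bounds for the rescaled energy}

\begin{proposition}[Lower bound]\label{propLiminf}
Let $u_j\in X$ and $L_j\to\infty$ satisfy $\cE(u_j)\le CL_j^3$. Set $B_j\coloneqq F_{u_j}(L_j\,\cdot)$ and $e_j\coloneqq e(u_j)(L_j\,\cdot)$. If $B_j\rightharpoonup B$ in $L^2$ and $e_j\,dx\to\mu$ vaguely as measures, then $B\in\cD$ and $\mu\ge w(|B|)\,dx$.
\end{proposition}
\begin{proof}
The fields $B_j$ are divergence-free and bounded in $L^1$, so $B\in\cD$. Let $\beta\mapsto\lambda\beta-\kappa$ be an affine function lying below $w$. By the definition of $w$, every tile $\tilde v$ of side $\ell$ satisfies $\lambda\int J_{\tilde v}-\kappa\ell^2\le\cG(\tilde v)$. Hence, for $v$ as in Lemma \ref{lemClose},
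\begin{equation}\label{slice}
 \int_{D_\ell}(\lambda J_v-\kappa)\le\cG(v)+C(1+|\lambda|)\,\ell^{-1/4}\bigl(\ell^2+\cG(v)\bigr).
\end{equation}

Let $\nu$ be a unit vector, and let $P$ be a closed cube with an edge parallel to $\nu$. On almost every slice of $L_jP$ orthogonal to $\nu$, the restriction $v$ of $u_j$ satisfies $J_v=F_{u_j}\cdot\nu$ and $|\nabla v|^2+J_v^2\le e(u_j)$. We integrate \eqref{slice} over the slices, divide by $L_j^3$, and let $j\to\infty$. This gives
\[
 \int_P(\lambda B\cdot\nu-\kappa)\,dx\le\mu(P).
\]
By Lebesgue's differentiation theorem, $\lambda B\cdot\nu-\kappa\le d\mu/dx$ a.e. Since $w$ is even and convex, we conclude by taking the supremum over a countable family of triples $(\lambda,\kappa,\nu)$.
\end{proof}

For the upper bound, we place an almost optimal planar pattern in each cube of a large grid, orthogonally to the prescribed field. The difficulty is to join the flux lines of neighbouring cubes with bounded energy density, and to compute the charge of the result. Both tasks become simple after lifting to $\Sp^3$, where there is no obstruction to extending maps over cells of dimension at most three.

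We let $\mathsf h:\Sp^3\subset\mathbb C^2\to\Sp^2$ be the Hopf map and set $\vartheta\coloneqq2\,\mathrm{Im}(\bar z\cdot dz)$. The orientations are chosen so that $d\vartheta=\mathsf h^*\omega$. For a map $z$ into $\Sp^3$ and a $1$-form $A$, we write $D_Az\coloneqq\nabla z-\frac i2z\otimes A$. Splitting $\nabla z$ into its horizontal and vertical parts, we find
\begin{equation}\label{covariant}
 4|D_Az|^2=|\nabla(\mathsf h\circ z)|^2+|z^*\vartheta-A|^2.
\end{equation}
Multiplying $z$ by $e^{i\chi/2}$ leaves $\mathsf h\circ z$ unchanged and adds $d\chi$ to $z^*\vartheta$.

\begin{proposition}[Upper bound]\label{propLimsup}
Let $A\in C_c^\infty(\R^3;\R^3)$, $B\coloneqq\curl A$ and $\delta>0$. There exists $C$ such that, for every sufficiently large $L$, there is a map $u\in X$, constant outside a ball, with
\[
 \cE(u)\le(\cW(B)+\delta)L^3,\qquad|\cQ(u)-\cH(B)L^4|\le CL^3.
\]
\end{proposition}
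\begin{proof}
We fix $\eps>0$ and an integer $K\ge10$, and we take $L\ge K^2$. In this proof, constants depend on $A$ and $\eps$, but not on $K$ or $L$. We set $A^L\coloneqq LA(\cdot/L)$ and $B^L\coloneqq\curl A^L=B(\cdot/L)$, so that
\[
 |\nabla A^L|\le C,\qquad|\nabla B^L|\le C/L.
\]
Let $A$ be supported in $(-R,R)^3$, with $R\ge1$. We let $\Omega$ be the union of the closed cubes $P$ of the grid $K\Z^3$ which meet $[-RL,RL]^3$.

\smallskip\noindent\textit{Step 1: the patterns.}
By the continuity of $w$, we can choose finitely many numbers $\beta_k>0$ with the following property: for each $\beta\in[0,\|B\|_\infty]$, there is $k$ with $\beta\le\beta_k$ and $w(\beta_k)\le w(\beta)+\eps$. Let $v_k$ and $v_k^0$ be the tiles given by Lemma \ref{lemTame} for $\beta_k$ and $\eps$, extended periodically to $\R^2$. Since $J_{v_k^0}$ has mean $\beta_k$, we can write $J_{v_k^0}=\beta_k+\partial_1a^k_2-\partial_2a^k_1$ with $a^k$ smooth and periodic.

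For a cube $P\subset\Omega$, let $b_P$ be the value of $B^L$ at its centre. We choose $k$ as above for $\beta=|b_P|$, and we set $t\coloneqq|b_P|/\beta_k\in[0,1]$. We also choose a positive orthonormal frame $(\tau_1,\tau_2,\nu)$ with $b_P=|b_P|\nu$. With a parameter $y_P\in\R^2$ to be fixed later, we define
\[
 V_P(x)\coloneqq v_k\bigl(y_P+\sqrt t\,(x\cdot\tau_1,x\cdot\tau_2)\bigr),
\]
and we define $V_P^0$ in the same way from $v_k^0$. For each $x$, the mean of $e(V_P)(x)$ as $y_P$ ranges over a period is at most the energy density of $v_k$. This is at most $w(|b_P|)+2\eps$.

We have $|\nabla V_P^0|\le C$ and $F_{V_P^0}=b_P+\curl a_P$ with $|a_P|\le C$, uniformly in $y_P$. On $P$, the field $b_P-B^L$ is divergence-free and bounded by $CK/L$. By the Poincar\'e lemma, it equals $\curl a_P'$ with $|a_P'|\le CK^2/L\le C$. Thus
\[
 F_{V_P^0}=\curl(A^L+a_P+a_P')\quad\text{on }P.
\]
Since $P$ is contractible, $V_P^0$ has a smooth lift $z_P:P\to\Sp^3$. After multiplying it by a phase, we may assume that $z_P^*\vartheta=A^L+a_P+a_P'$. By \eqref{covariant}, $|D_{A^L}z_P|\le C$.

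\smallskip\noindent\textit{Step 2: joining the patterns.}
Let $P'$ and $P''$ be the closed cubes concentric with $P$, of sides $K-2$ and $K-4$. We set $z\coloneqq z_P$ on each $P'$. On the closure of $\R^3\setminus\Omega$, where $A^L=0$, we let $z$ be a constant. These sets are pairwise disjoint unions of closed unit cubes of $\Z^3$.

We give $z$ arbitrary values at the remaining vertices of $\Z^3$. Then we extend it successively over the remaining edges, faces and unit cubes. Let $S$ be such a cell, and suppose that the tangential part of $D_{A^L}z$ is bounded by a constant on $\partial S$. We pick $x_S\in S$ and set $\chi(x)\coloneqq A^L(x_S)\cdot x$, so that $|A^L-\nabla\chi|\le C$ on $S$. The map $e^{-i\chi/2}z$ is then $C$-Lipschitz on $\partial S$. We extend it by Lemma \ref{lemExt} and multiply the extension by $e^{i\chi/2}$. After three rounds, we obtain a Lipschitz map $z:\R^3\to\Sp^3$ with $|D_{A^L}z|\le C$.

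We set $U\coloneqq\mathsf h\circ z$ and $\alpha\coloneqq z^*\vartheta$. Then $U=V_P^0$ on each $P'$, and $\curl\alpha=F_U$. Outside $\Omega$, the map $U$ is constant and $\alpha=0$. By \eqref{covariant}, $|\nabla U|+|\alpha-A^L|\le C$. An integration by parts gives
\begin{equation}\label{chargeU}
 16\pi^2\bigl|\cQ(U)-\cH(B)L^4\bigr|=\Bigl|\int_\Omega(\alpha-A^L)\cdot(F_U+B^L)\Bigr|\le CL^3.
\end{equation}

\smallskip\noindent\textit{Step 3: inserting the almost optimal patterns.}
Let $\eta_P$ be a cut-off function with values in $[0,1]$, supported in $P'$, equal to one on $P''$, and with $|\nabla\eta_P|\le C$. For $s\in[0,1]$, we define $u^s\coloneqq U$ outside the cubes $P'$, and
\[
 u^s\coloneqq\frac{Y^s}{|Y^s|},\qquad Y^s\coloneqq V_P^0+s\eta_P(V_P-V_P^0)\quad\text{in }P'.
\]
We have $|Y^s|\ge1/2$ and $|\nabla Y^s-s\eta_P\nabla V_P|\le C$. Consequently $|\Lambda^2\nabla Y^s|\le|F_{V_P}|+C|\nabla V_P|+C$, and
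\begin{equation}\label{layer}
 e(u^s)\le C\bigl(1+e(V_P)\bigr)\quad\text{in }P.
\end{equation}
By dominated convergence, $s\mapsto F_{u^s}$ is continuous in $L^1\cap L^2$. Hence the integer $\cQ(u^s)$ does not depend on $s$. The map $u\coloneqq u^1$ therefore satisfies \eqref{chargeU} as well.

We have $u=V_P$ in $P''$ and $|P\setminus P''|\le12K^2$. By \eqref{layer} and the mean value computed in Step 1, we can choose each $y_P$ so that
\[
 \int_Pe(u)\le\int_{P''}e(V_P)+C\int_{P\setminus P''}\bigl(1+e(V_P)\bigr)\le\Bigl(w(|b_P|)+2\eps+\frac CK\Bigr)K^3.
\]
Summing over $P$, we obtain a Riemann sum, and thus
\[
 \limsup_{L\to\infty}L^{-3}\cE(u)\le\cW(B)+(2R)^3\Bigl(2\eps+\frac CK\Bigr).
\]
It remains to choose first $\eps$ small and then $K$ large.
\end{proof}

\subsection{Convergence of the least energy and of almost minimizers}
The rescaled fluxes may split into parts which move away from each other. As in \cite{NO,dCNRV,GN}, we capture these parts by ordering the unit cubes according to their mass. The helicity is shared among the parts without loss, and the strict concavity of $t\mapsto t^{3/4}$ leaves only one of them.

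\begin{proof}[Proof of Theorems \ref{thmLimit} and \ref{thmShape}]
By reflection, it suffices to consider $Q>0$.

\smallskip\noindent\textit{Step 1: the upper bound.}
Let $\delta>0$. By Lemma \ref{lemDensity}, there is $B=\curl A$, with $A\in C_c^\infty$, such that $\cH(B)=1$ and $\cW(B)\le c_*+\delta$. We apply Proposition \ref{propLimsup} with $L=Q^{1/4}$, and then Lemma \ref{lemSub}. For large $Q$, we obtain
\begin{equation}\label{twoPass}
 E^c[Q]\le(c_*+2\delta)Q^{3/4}+E^c[l]\quad\text{for some $l$ with }|l|\le C_\delta Q^{3/4}.
\end{equation}
Since $E^c[l]\le|l|E^c[1]$, this shows that $E^c[Q]\le C|Q|^{3/4}$ for all $Q$. Inserting this bound in \eqref{twoPass}, we find $E^c[l]=O(Q^{9/16})$. As $\delta$ is arbitrary,
\begin{equation}\label{upper}
 \limsup_{Q\to\infty}Q^{-3/4}E[Q]\le c_*.
\end{equation}

\smallskip\noindent\textit{Step 2: splitting into components.}
Let $u_j$ and $L_j$ be as in Theorem \ref{thmShape}, and let $B_j$ and $e_j$ be as in Proposition \ref{propLiminf}. Then $\cH(B_j)=1$. By \eqref{upper}, we may assume that $\int e_j\to c_0\le c_*$. In particular, $B_j$ is bounded in $L^1\cap L^2$.

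For each $j$, we list distinct unit cubes $P_j^1,P_j^2,\dots$ of $\Z^3$, including all those on which $B_j$ does not vanish, so that the masses $m_j^i\coloneqq\int_{P_j^i}|B_j|$ are non-increasing in $i$. Then $m_j^i\le C/i$. Let $x_j^i$ be the centre of $P_j^i$. After a diagonal extraction, we may assume the following:
\begin{itemize}
\item for all $i$ and $i'$, the sequence $x_j^i-x_j^{i'}$ either is eventually constant or tends to infinity;
\item for all $i$, $B_j(x_j^i+\cdot)\rightharpoonup B^i$ in $L^2$, and $e_j(x_j^i+\cdot)\,dx\to\mu^i$ vaguely.
\end{itemize}
The first alternative in the first item defines an equivalence relation. We let $\cI$ contain one index from each class. For finitely many $i\in\cI$ and fixed $R$, the balls $x_j^i+\Ball_R$ are disjoint when $j$ is large. Proposition \ref{propLiminf} therefore gives $B^i\in\cD$ and
\begin{equation}\label{energySplit}
 \mu^i\ge w(|B^i|)\,dx,\qquad\sum_{i\in\cI}\cW(B^i)\le\sum_{i\in\cI}\mu^i(\R^3)\le c_0.
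\end{equation}
In particular, $\sum_{i\in\cI}(\|B^i\|_1+\|B^i\|_2^2)<\infty$.

\smallskip\noindent\textit{Step 3: no helicity is lost.}
We claim that
\begin{equation}\label{helicitySplit}
 \sum_{i\in\cI}\cH(B^i)=1.
\end{equation}
First let $k$ be a continuous matrix-valued kernel with compact support. Given $I\in\mathbb N$, we take a finite set $\cI'\subset\cI$ and a radius $R$ such that the disjoint balls $x_j^i+\Ball_R$, $i\in\cI'$, contain $P_j^1,\dots,P_j^I$ for large $j$. The convolution $k*B_j(x_j^i+\cdot)$ converges locally uniformly to $k*B^i$. Hence the integral of $B_j\cdot(k*B_j)$ over these balls converges to $\sum_{i\in\cI'}\int_{\Ball_R}B^i\cdot(k*B^i)$.

Each cube interacts through $k$ with a bounded number of cubes. The integral over the complement of the balls is therefore bounded by
\[
 C_k\Bigl(\sup_{i>I}m_j^i\Bigr)\sum_{i}m_j^i\le\frac{C_k}{I}.
\]
Letting $j\to\infty$, $R\to\infty$, $\cI'\uparrow\cI$ and $I\to\infty$, in this order, we obtain
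\[
 \int B_j\cdot(k*B_j)\to\sum_{i\in\cI}\int B^i\cdot(k*B^i).
\]
Now, for any $\eta>0$, we can write $\cK=k+k_1+k_2$ with $k$ as above and $\|k_1\|_1+\|k_2\|_\infty\le\eta$. Then
\[
 \Bigl|\int B\cdot\bigl((\cK-k)*B\bigr)\Bigr|\le\eta\bigl(\|B\|_2^2+\|B\|_1^2\bigr).
\]
The right-hand side is $O(\eta)$ for $B=B_j$, and also after summation over the fields $B^i$. This proves \eqref{helicitySplit}.

\smallskip\noindent\textit{Step 4: there is only one component.}
By \eqref{isop}, \eqref{energySplit} and \eqref{helicitySplit},
\[
 c_*\ge c_0\ge\sum_{i\in\cI}\cW(B^i)\ge c_*\sum_{i\in\cI}|\cH(B^i)|^{3/4}\ge c_*\Bigl(\sum_{i\in\cI}|\cH(B^i)|\Bigr)^{3/4}\ge c_*.
\]
Hence equality holds throughout, and $c_0=c_*$. We can choose maps $u_j$ as above along any sequence $Q_j\to\infty$, so $Q^{-3/4}E[Q]\to c_*$.

By strict concavity, there is exactly one $i\in\cI$ with $\cH(B^i)\ne0$. For this index, $\cH(B^i)=1$ and $\cW(B^i)=c_*$, so $B^i$ is a minimizer of \eqref{limitProblem}. By \eqref{energySplit}, $\mu^i=w(|B^i|)\,dx$, and its total mass is $c_*=\lim\int e_j$. Since no mass is lost, the vague convergence to $\mu^i$ extends to bounded continuous test functions. Theorem \ref{thmShape} follows with $x_j\coloneqq L_jx_j^i$.
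\end{proof}

\section{Existence of minimizers for large charges}\label{secExist}
In this section we prove Theorem \ref{thmExist}. The growth law shows that one component of a generalized minimizer carries a charge $Q-o(Q)$, but it says nothing about the rest. To deal with the rest, we show that the main component can absorb a charge $l$ at a cost of order $|l|^{1/2}+|l|\,Q^{-1/4}$. When $1\ll|l|\ll Q$, this is much less than the energy $|l|^{3/4}$ of separate components.

\subsection{Absorption of charge by linking}

\begin{lemma}[Insertion of a string]\label{lemString}
There exist $a\in(0,1)$, $r_0\ge2$ and $C>0$ with the following property. Let $Q\ge1$ be an integer, and let $r_0\le r\le aQ^{1/4}$. For each choice of sign, there is an integer $l$ of that sign such that
\[
 ar^2\le|l|\le r^2/a,\qquad E[Q+l]\le E[Q]+Cr.
\]
\end{lemma}
\begin{proof}
We set $L\coloneqq Q^{1/4}$ and take $u\in X$ with $\cQ(u)=Q$ and $\cE(u)\le E[Q]+1$. By Theorem \ref{thmLimit}, $\cE(u)\le C_0L^3$ for an absolute constant $C_0\ge1$. We write $F\coloneqq F_u$ and $A\coloneqq A_F$. Then $\|F\|_1$, $\|F\|_2^2$ and $\|F\|_{3/2}^{3/2}$ are all at most $C_0L^3$. We assume that $2\le r\le L/C_0$.

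\smallskip\noindent\textit{Step 1: many discs carry a large flux.}
For $k=1,2,3$, let $\sigma_k$ be the uniform probability measure on the disc of radius $r$ centred at the origin in the plane $\{x_k=0\}$. We set $f_k\coloneqq F^k*\sigma_k$ and $f\coloneqq(f_1,f_2,f_3)$. By \eqref{biot},
\[
 \Bigl|\int A\cdot(f-F)\Bigr|=\Bigl|\sum_k\int(A^k*\sigma_k-A^k)F^k\Bigr|\le r\|\nabla A\|_2\|F\|_2\le C_0rL^3\le L^4.
\]
Since $\int A\cdot F=16\pi^2L^4$, we get $\int A\cdot f\ge L^4$. As $\|A\|_3\le CL^2$, there is an index $k$ with $\int|f_k|^{3/2}\ge cL^3$. On the other hand, for $\kappa\in(0,1)$,
\[
 \int_{\{|f_k|<\kappa\}\cup\{|f_k|>1/\kappa\}}|f_k|^{3/2}\le\sqrt\kappa\,\bigl(\|F\|_1+\|F\|_2^2\bigr)\le2\sqrt\kappa\,C_0L^3.
\]
We can thus fix an absolute constant $\kappa$ such that
\begin{equation}\label{goodSet}
 \bigl|\{\xi\in\R^3\mid\kappa\le|f_k(\xi)|\le1/\kappa\}\bigr|\ge cL^3.
\end{equation}

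\smallskip\noindent\textit{Step 2: opening a tube.}
Let $\gamma$ be the oriented boundary of the disc supporting $\sigma_k$, parametrized by arc length $s$. Let $T_\rho$ be its closed $\rho$-neighbourhood. On $T_1$ we use positively oriented tubular coordinates $(s,y)$, with $y\in\R^2$ and $|y|\le1$. They are bi-Lipschitz, uniformly in $r\ge2$.

We fix a smooth function $\phi:[0,1]\to[0,1]$ which vanishes on $[0,1/2]$ and equals one near $1$. We define $\Psi(s,y)\coloneqq(s,\phi(|y|)y)$ in $T_1$, and we extend $\Psi$ by the identity. Its Lipschitz constant is bounded independently of $r$. In Lemma \ref{lemOpen}, we have $\int m\le CrL^3$. By \eqref{goodSet} and Markov's inequality, there is a set of points $\xi$ of positive measure for which
\begin{equation}\label{goodXi}
 \kappa\le|f_k(\xi)|\le1/\kappa,\qquad m(\xi)\le Cr.
\end{equation}
We choose such a $\xi$ for which the conclusions of Lemma \ref{lemOpen} hold, together with Stokes' formula
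\begin{equation}\label{stokes}
 \oint q(s)\,ds=\pi r^2f_k(\xi),\qquad q(s)\coloneqq A(\xi+\gamma(s))\cdot\gamma'(s).
\end{equation}
This formula holds for a.e.\ $\xi$, by mollification of $A$. In the tube $\xi+T_{1/2}$, we have
\[
 u_\xi=p(s)\coloneqq u(\xi+\gamma(s)),\qquad F_{u_\xi}=0,\qquad\Psi_\xi^*A=q(s)\,ds.
\]
Moreover, $\int|p'|^2\,ds\le Cr$ and $\cE(u_\xi)\le\cE(u)+Cr$.

\smallskip\noindent\textit{Step 3: inserting the string.}
There is a closed $H^1$ curve $O(s)\in SO(3)$ with $O(s)\np=p(s)$ and $|O'|\le C(1+|p'|)$. To construct it, we transport a frame parallel along $p$, and we close it up by a uniform rotation about $\np$ of total angle at most $\pi$.

We fix smooth maps $v_\pm:\R^2\to\Sp^2$ of degree $\pm1$ which are equal to $\np$ for $|y|\ge1/4$. We define
\[
 \tilde u\coloneqq O(s)v_\pm(y)\quad\text{in }\xi+T_{1/2},\qquad\tilde u\coloneqq u_\xi\quad\text{elsewhere}.
\]
In the tube, the derivatives of $\tilde u$ with respect to $y$ are bounded, so $e(\tilde u)\le C(1+|p'|^2)$. Hence $\tilde u\in X$ and
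\begin{equation}\label{stringEnergy}
 \cE(\tilde u)\le E[Q]+Cr.
\end{equation}
The field $\Xi\coloneqq F_{\tilde u}-F_{u_\xi}$ belongs to $\cD$. It vanishes outside the tube and equals $F_{\tilde u}$ inside, so $\|\Xi\|_2^2\le Cr$. Its flux through almost every cross-section is $\pm4\pi$. Using \eqref{stokes}, we obtain
\[
 \cQ(\tilde u)=\cQ(u_\xi)+\frac{2}{16\pi^2}\int\Psi_\xi^*A\cdot\Xi+\cH(\Xi)=Q\pm\frac{r^2}{2}f_k(\xi)+\cH(\Xi).
\]

It remains to bound $\cH(\Xi)$. Every ball of radius $\rho$ meets $T_1$ in a set of measure at most $C\min\{\rho^3,\rho\}$. Therefore $\sup_x\int_{T_1}|x-x'|^{-2}\,dx'\le C$, and Schur's test gives
\[
 |\cH(\Xi)|\le C\|\Xi\|_2^2\le Cr.
\]
By \eqref{goodXi}, if $r_0$ is large and $r\ge r_0$, then $l\coloneqq\cQ(\tilde u)-Q$ satisfies $\kappa r^2/4\le|l|\le r^2/\kappa$. Its sign is determined by the choice of $v_\pm$. In view of \eqref{stringEnergy}, the lemma holds with $a\coloneqq\min\{\kappa/4,1/C_0\}$.
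\end{proof}

By repeating the insertion, we can reach any prescribed charge.

\begin{proposition}[Cost of absorption]\label{propAbsorb}
There exists $C_1$ such that, for all integers $Q\ge1$ and $n,n'\in[Q,2Q]$,
\[
 E[n']\le E[n]+C_1\psi(|n'-n|),\qquad\psi(l)\coloneqq l^{1/2}+l\,Q^{-1/4}.
\]
\end{proposition}
\begin{proof}
We argue by induction on $l\coloneqq|n'-n|$. Let $a$, $r_0$ and $C$ be as in Lemma \ref{lemString}, and set $r\coloneqq\min\{\sqrt{al},\,aQ^{1/4}\}$.

If $r<r_0$, then $l$ is bounded by an absolute constant, because $l\le Q$. In this case the claim follows from Lemma \ref{lemSub}, provided that $C_1$ is large.

If $r\ge r_0$, we apply Lemma \ref{lemString} to the charge $n$. Since $r^2/a\le l$, it gives an integer $n''$ between $n$ and $n'$ with $|n''-n|\ge ar^2$ and $E[n'']\le E[n]+Cr$. For either value of $r$, we have
\[
 \psi(l)-\psi(|n'-n''|)\ge ar^2\Bigl(\frac1{2\sqrt l}+Q^{-1/4}\Bigr)\ge\frac{a^2}{2}\,r.
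\]
If $C_1\ge2C/a^2$, the claim follows from the induction hypothesis for the pair $(n'',n')$.
\end{proof}

\subsection{Generalized minimizers have one large component}

\begin{proof}[Proof of Theorem \ref{thmExist}]
Let $Q_1,\dots,Q_M$ satisfy \eqref{splitting}. By reflection, we may assume that $Q\ge0$. By Lemma \ref{lemDensity} and Theorem \ref{thmLimit},
\begin{equation}\label{sum34}
 \sum_i|Q_i|^{3/4}\le CQ^{3/4}.
\end{equation}
This proves the first assertion for $Q$ in any bounded range. It therefore suffices to consider a sequence of splittings with $Q\to\infty$, and to show that $\sum_{i\ge2}|Q_i|$ stays bounded when $Q_1$ is the largest of the $Q_i$.

We first prove that $Q_1/Q\to1$. We set $\theta_i\coloneqq Q_i/Q$ and fix a small $\eta>0$. By \eqref{sum34}, and by Theorem \ref{thmLimit} together with \eqref{splitting}, we have
\[
 \sum_{|\theta_i|\le\eta}|\theta_i|\le C\eta^{1/4},\qquad\sum_{|\theta_i|>\eta}|\theta_i|^{3/4}\le1+o(1).
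\]
The second inequality gives $\theta_1\le1+o(1)$. Since $\sum_i\theta_i=1$, we also have
\[
 1-C\eta^{1/4}\le\sum_{\theta_i>\eta}\theta_i\le\theta_1^{1/4}\,(1+o(1)).
\]
As $\eta$ is arbitrary, $\theta_1\to1$.

Now we let the main component absorb the others. We set $S\coloneqq\sum_{i\ge2}|Q_i|$ and $l\coloneqq|Q-Q_1|$, so that $l\le S$ and $l=o(Q)$. By Lemma \ref{lemDensity}, \eqref{splitting} and Proposition \ref{propAbsorb},
\[
 cS^{3/4}\le\sum_{i\ge2}E[Q_i]\le E[Q]-E[Q_1]\le C\bigl(l^{1/2}+l\,Q^{-1/4}\bigr)\le CS^{1/2}+C\Bigl(\frac lQ\Bigr)^{1/4}S^{3/4}.
\]
For large $Q$, the last term is at most half of the left-hand side. Hence $S$ is bounded, which proves the first assertion.

Statement (i) is the case $M=2$. Statement (ii) is trivial for $Q=0$. For $Q\ne0$, it follows by applying the first assertion to the splitting in Theorem \ref{thmLY}(ii) and taking $Q'=Q_1$.
\end{proof}

\begin{remark}\label{remFinal}
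Our method does not exclude that a component of bounded charge escapes to infinity. To obtain minimizers for all large $Q$, it would suffice to prove that $E[Q]-E[Q-l]<E[l]$ for $0<|l|\le N_0$ and all large $Q$. For such $l$, Proposition \ref{propAbsorb} only shows that the left-hand side is bounded. We also do not know the value of $c_*$, or whether the minimizer of \eqref{limitProblem} is unique up to rigid motions and sign.
\end{remark}

\end{document}
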